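\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\kk{\mathbf{k}}
\def\I{{\rm I}}
\def\diag{{\rm diag}}
\def\tr{{\rm tr}}
\def\La{\Lambda}

\begin{document}

\title[BT and sums of squares]
{B\"acklund transformations, sums of squares\\ on the torus, and wavelets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The Fej\'er--Riesz theorem writes a non-negative trigonometric
polynomial in one variable as one Hermitian square. In two variables
several squares are needed, and the known bounds on their number grow
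with the degree. We adapt the algebraic B\"acklund transformations
(BTs) that Dai and Terng used for Ward solitons, and prove the
following in two variables, with real or complex coefficients:
(i) If a matrix trigonometric polynomial is $B^*B$ with $B$ rational,
then it is $A^*A$ with $A$ a trigonometric polynomial of the same size
as $B$. (ii) A non-negative matrix of rank $r$ has such a factor with
$r+1$ rows, and we determine when $r$ rows suffice. In particular,
every non-negative trigonometric polynomial is $|p|^2+|q|^2$.
(iii) The matrix extension problem always has a solution: orthonormal
columns of trigonometric polynomials can be completed to a unitary
matrix of trigonometric polynomials. (iv) Hence every compactly
supported orthonormal scaling function on $\R^2$ has compactly
supported orthonormal wavelets.
\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

Let $\kk$ be $\R$ or $\C$, and let
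$$R=\kk[z^{\pm1},w^{\pm1}],\qquad K=\kk(z,w).$$
The elements of $R$, viewed as functions on the torus
$T^2=\{|z|=|w|=1\}$, are the {\it trigonometric polynomials} in two
variables. For a matrix $A$ over $K$, set
$$A^*(z,w)=\overline{A(1/\bar z,1/\bar w)}^{\,T}.$$
On $T^2$ this is the usual adjoint. We call $H=H^*$ {\it non-negative}
if it is positive semi-definite at each point of $T^2$ where it is
defined. Given a non-negative $n\times n$ matrix $H$ over $R$, the
{\it Fej\'er--Riesz problem} is to find an $N\times n$ matrix $A$ over
$R$, with $N$ as small as possible, such that
\begin{equation}\label{FR}
A^*A=H.
\end{equation}
For $n=1$, this asks for a sum of $N$ Hermitian squares.

A square matrix $U$ over $K$ is {\it unitary} if it satisfies the
reality condition $U^*U=\I$. Unitary matrices over $R$ are known in
signal processing as paraunitary matrices. The {\it matrix extension
problem} asks whether every matrix $V$ over $R$ with $V^*V=\I$ consists
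of the first columns of a unitary matrix over $R$. This is the step
that leads from a compactly supported orthonormal scaling function to
compactly supported orthonormal wavelets.

Both problems are well understood in one variable. The matrix
Fej\'er--Riesz theorem solves \eqref{FR} with $N$ equal to the rank of
$H$, and Lawton, Lee and Shen gave an algorithm for matrix extension in
\cite{LLS}.

There are several results on \eqref{FR} in two variables. Geronimo and
Woerdeman characterized in \cite{GW} the positive polynomials that are
the square of one stable polynomial. Dritschel proved in \cite{Dr04}
that \eqref{FR} is solvable for some $N$ if $H$ is strictly positive.
Scheiderer's theorem on compact real surfaces \cite{Sch06} gives the
same for scalar $H$ with zeros. For non-negative matrices, Dritschel
\cite{Dr25} gives a number of Hermitian squares that is at most twice
the degree in one of the variables. These results do not bound $N$
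independently of the degree. Such bounds were known when denominators
are allowed: Pfister's theory of quadratic forms gives rational factors
(cf.\ \cite{Lam}), and the denominators in one of the two variables can
be removed (cf.\ Cassels \cite{Ca} and Kummert \cite{Ku}). For the
matrix extension problem in several variables we refer to
\cite{PKV,KPS}. The Quillen--Suslin theorem gives an invertible
extension, but not a unitary one. As far as we know, both the existence
of a uniform bound for $N$ and the matrix extension problem were open
in two variables.

We settle both. Our results are:
\begin{enumerate}
\item If \eqref{FR} has a solution over $K$, then it has a solution
over $R$ with the same $N$ (Theorem \ref{main}).
\item If $H$ has rank $r$, then the least $N$ is $r$ or $r+1$. It is
$r$ exactly when the greatest common divisor of the $r\times r$ minors
of $H$ is of the form $p^*p$ (Theorem \ref{rows}). So a non-negative
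trigonometric polynomial is a sum of two Hermitian squares.
\item Every Hermitian projection over $R$ is conjugate to a constant
one by a unitary matrix over $R$, and the matrix extension problem is
always solvable (Theorem \ref{ext}).
\end{enumerate}
The analogous statements for the affine plane are false. Motzkin's
polynomial is a sum of squares in $\R(x,y)$ but not in $\R[x,y]$. There
is no bound on the number of squares needed for sums of squares in
$\R[x,y]$ \cite{CDLR}. And Parimala found positive definite unimodular
forms over $\R[x,y]$ that are not equivalent to constant ones
\cite{Pa}. Statement (2) has the same shape as the result of Hanselka
and Sinn \cite{HS} for matrices over $\R[t]$.

Our method comes from the work of Dai and Terng \cite{DT} on Ward
solitons. They multiply by a simple element of Uhlenbeck \cite{Uh},
whose projection is chosen so that a residue vanishes. The image of the
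projection depends rationally on a second variable, and a multiple pole
is analysed one order at a time through its leading Laurent coefficient
(see \cite[sections 3, 4, 8]{DT}). We use such BTs to remove the poles
of a solution of \eqref{FR}, with $w$ as the spectral parameter and $z$
as the second variable.

Applied directly, this only trades poles in $w$ for poles in $z$,
because the Hermitian projection onto a polynomial subbundle has
denominators. The new step is to let the projection depend on the
spectral parameter too. The residue conditions involve only its value
at the pole, and that value need not be Hermitian. We show that it can
be prescribed while the projection stays polynomial in both variables.
In arithmetic language, a BT is a step in Kneser's method of
neighbouring lattices \cite{Kne}, and our interpolation theorem plays
the role of strong approximation.

In section 2 we construct the BTs, and in section 3 the projections
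that they require. We remove all denominators in section 4 and
determine the least number of squares in section 5. Section 6 treats
matrix extension, wavelets and Wannier functions. In section 7 we
explain what fails, and what remains open, in more variables.

\section{Algebraic B\"acklund transformations}

Let $F=\kk(w)$ and $S=F[z^{\pm1}]$. Then $R\subset S\subset K$, and
each of these rings is stable under $*$. A matrix over $S$ is a Laurent
polynomial in $z$ whose coefficients are rational in $w$.

By a {\it prime} we mean a monic irreducible $P\in\kk[w]$ other than
$w$. We fix a root $w_0$ of $P$ and put $\kappa=\kk(w_0)$, which is
$\R$ or $\C$. The only other possible root of $P$ is $\bar w_0$.

For a matrix $A$ over $S$, let $\nu_P(A)$ be the least $m\geq0$ such
that $P^mA$ has no pole at $w=w_0$. Only finitely many $\nu_P(A)$ are
non-zero, and $A$ is a matrix over $R$ if and only if they all vanish.
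If $\nu_P(A)=0$, then setting $w=w_0$ gives a matrix $A(w_0)$ over
$\kappa[z^{\pm1}]$. If also $A(w_0)=0$, then $\nu_P(P^{-1}A)=0$. Let
$\hat P$ be the prime with root $1/\bar w_0$. Then
\begin{equation}\label{dual}
\nu_{\hat P}(A)=\nu_P(A^*).
\end{equation}

\begin{lem}\label{circle}
Suppose $A$ is a matrix over $S$ and $H=A^*A$ is a matrix over $R$. If
$|w_0|=1$, then $\nu_P(A)=0$.
\end{lem}

\begin{proof}
Write $A=\sum_j A_j(w)z^j$. At a point $w$ of the unit circle that is
not a pole, Parseval's identity gives
$$\sum_j\tr\big(A_j(w)^*A_j(w)\big)
=\frac1{2\pi}\int_0^{2\pi}\tr H(e^{i\theta},w)\,d\theta .$$
The right hand side is bounded. So the rational matrices $A_j$ have no
poles on the circle.
\end{proof}

Now let $|w_0|\neq1$, so that $\hat P\neq P$. The function
$$b_P=\frac{P}{w^{\deg P}P^*}$$
is a constant multiple of $P/\hat P$, and $b_P^*b_P=1$. A {\it
Hermitian projection over $R$} is a matrix $\pi$ over $R$ with
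$\pi=\pi^*=\pi^2$. Write $\pi^\perp=\I-\pi$, and call
$$g_{P,\pi}=b_P\,\pi+\pi^\perp$$
a {\it simple element}. It is a unitary matrix over $S$, and
$g_{P,\pi}^*=b_P^{-1}\pi+\pi^\perp$. When $\kk=\C$ and $\pi$ is
constant, this is a simple element in the sense of \cite{Uh,DT}, with
the unit circle in place of the real line.

\begin{thm}[Algebraic B\"acklund transformation]\label{BT}
Let $A$ be an $N\times n$ matrix over $S$ such that $H=A^*A$ is a
matrix over $R$, and let $P$ be a prime with $m=\nu_P(A)\geq1$. Set
$$m'=\nu_P(A^*),\qquad A_0=(P^mA)(w_0),\qquad B_0=(P^{m'}A^*)(w_0).$$
\begin{enumerate}
\item We have $|w_0|\neq1$ and $B_0A_0=0$.
\item Suppose $\pi$ is a Hermitian projection over $R$ with
\begin{equation}\label{res}
\pi^\perp(w_0)A_0=0,\qquad B_0\,\pi(w_0)=0.
\end{equation}
Then $\tilde A=g_{P,\pi}A$ is a matrix over $S$ with
$\tilde A^*\tilde A=H$. Moreover, $\nu_P(\tilde A)\leq m-1$, and
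$\nu_{P'}(\tilde A)\leq\nu_{P'}(A)$ for every other prime $P'$.
\end{enumerate}
\end{thm}

\begin{proof}
(1) Lemma \ref{circle} gives $|w_0|\neq1$. Since $m+m'\geq1$, we have
$$B_0A_0=(P^{m+m'}H)(w_0)=0.$$

(2) The equality $\tilde A^*\tilde A=H$ holds because $g_{P,\pi}$ is
unitary. Write
$$P^{m-1}\tilde A=\frac{b_P}{P}\,\pi\,(P^mA)+\frac1P\,\pi^\perp(P^mA).$$
The first term has no pole at $w_0$. Neither has the second, by the
first equation in \eqref{res}. So $\nu_P(\tilde A)\leq m-1$. Next,
$$P^{m'}\tilde A^*=b_P^{-1}(P^{m'}A^*)\,\pi+(P^{m'}A^*)\,\pi^\perp .$$
The pole of $b_P^{-1}$ at $w_0$ is simple, and its residue is cancelled
by the second equation in \eqref{res}. So $\nu_P(\tilde A^*)\leq m'$.
By \eqref{dual}, this says $\nu_{\hat P}(\tilde A)\leq\nu_{\hat P}(A)$.
At all remaining primes $g_{P,\pi}$ has no pole.
\end{proof}

Condition \eqref{res} says that the image of $\pi(w_0)$ contains the
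image of $A_0$ and lies in the kernel of $B_0$. If $\pi$ were
independent of $w$, it would be the orthogonal projection onto its
image, and in general this is only rational in $z$. When $\pi$ depends
on $w$, the condition $\pi=\pi^*$ relates $\pi(w_0)$ to
$\pi(1/\bar w_0)$ and not to itself. We use this freedom in the next
section.

\section{Unitary matrices with a prescribed value}

We recall the scalar Fej\'er--Riesz theorem. If $f\in\kk[w^{\pm1}]$ is
non-negative on the unit circle, then $f=\ell^*\ell$ for some
$\ell\in\kk[w]$ whose degree is at most that of $f$. If $f$ is strictly
positive, we may take
\begin{equation}\label{outer}
\ell(w)=\exp\left(\frac1{4\pi}\int_0^{2\pi}
\frac{e^{i\theta}+w}{e^{i\theta}-w}\,\log f(e^{i\theta})\,d\theta\right),
\qquad |w|<1.
\end{equation}
The coefficients of this $\ell$ depend smoothly on those of $f$.

For $i\neq j$, let $e_{ij}(a)$ be the elementary matrix with $1$ on the
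diagonal, $a$ in place $(i,j)$, and $0$ elsewhere.

\begin{thm}\label{interp}
Let $P$ be a prime with $|w_0|\neq1$, and let $X$ be a product of
elementary $N\times N$ matrices over $\kappa[z^{\pm1}]$. Then there is a
unitary matrix $U$ over $R$ with $U(w_0)=X$.
\end{thm}

\begin{proof}
The values $U(w_0)$ of the unitary matrices over $R$ form a group
$\Gamma$. It suffices to show that $\Gamma$ contains each $e_{ij}(a)$,
and for this we may assume $N=2$ and $(i,j)=(1,2)$. We have
$e_{12}(a)e_{12}(a')=e_{12}(a+a')$ and
\begin{equation}\label{conj}
\diag(u,1)\,e_{12}(a)\,\diag(u,1)^{-1}=e_{12}(ua).
\end{equation}
The matrix $\diag(z^j,1)$ is unitary for each $j\in\Z$. So we only need
to prove that the additive group
$$\mathcal C=\{c\in\kappa\mid e_{12}(c)\in\Gamma\}$$
is all of $\kappa$.

Let $\rho=P^*P$. For small real $t$, the function $2-t^2\rho$ is
positive on the circle. Let $\ell_t$ be its factor \eqref{outer}, so
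that $\ell_0=\sqrt2$. Put
$$p=1-t^2\rho,\qquad q=tP\ell_t,\qquad
U_t=\begin{pmatrix}p&q^*\\-q&p\end{pmatrix}.$$
Then $p=p^*$ and
$$p^2+q^*q=(1-t^2\rho)^2+t^2\rho\,(2-t^2\rho)=1.$$
So $U_t$ is a unitary matrix over $\kk[w^{\pm1}]$. At $w_0$ we have
$p=1$ and $q=0$. Hence
$$U_t(w_0)=e_{12}(c(t)),\qquad c(t)=t\,P^*(w_0)\,\ell_t^*(w_0).$$
The curve $c$ is smooth and lies in $\mathcal C$. Also $c(0)=0$, and
$c'(0)=\sqrt2\,P^*(w_0)$ is non-zero because $|w_0|\neq1$.

If $\kappa=\R$, this shows that $\mathcal C$ contains an interval.
Suppose $\kappa=\C$. Let $u=i$ if $\kk=\C$, and $u=w$ if $\kk=\R$. Then
$\diag(u,1)$ is a unitary matrix over $R$, and $u_0=u(w_0)$ is not
real. By \eqref{conj}, $u_0\,\mathcal C\subset\mathcal C$. The map
$$(t,t')\mapsto c(t)+u_0\,c(t')$$
takes values in $\mathcal C$ and is a local diffeomorphism from $\R^2$
to $\C$ at the origin. In either case $\mathcal C$ is an open subgroup
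of $\kappa$, so $\mathcal C=\kappa$.
\end{proof}

\begin{cor}\label{proj}
Let $|w_0|\neq1$. Let $A_0$ and $B_0$ be $N\times n$ and $n\times N$
matrices over $\kappa[z^{\pm1}]$ with $B_0A_0=0$. Then there is a
Hermitian projection $\pi$ over $R$ that satisfies \eqref{res}.
\end{cor}

\begin{proof}
The ring $\kappa[z^{\pm1}]$ is Euclidean. So row reduction gives a
product $X$ of elementary matrices such that
$$XA_0=\begin{pmatrix}A_1\\0\end{pmatrix},$$
where the $r$ rows of $A_1$ are linearly independent over $\kappa(z)$.
Write $B_0X^{-1}=(B_1,B_2)$, where $B_1$ has $r$ columns. Then
$B_1A_1=B_0A_0=0$, hence $B_1=0$. With $\pi_0=\diag(\I_r,0)$, we get
$$\pi_0^\perp XA_0=0,\qquad B_0X^{-1}\pi_0=0.$$
Choose $U$ as in Theorem \ref{interp} and set $\pi=U^*\pi_0U$. This is
a Hermitian projection over $R$. Since $U^*=U^{-1}$, its value at $w_0$
is $X^{-1}\pi_0X$, and \eqref{res} follows.
\end{proof}

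\begin{eg}
A residue that needs a $w$-dependent projection.

Let $P=w-\frac12$. The construction above with $t^2=4/5$ gives the
unitary matrix
$$U=\frac15\begin{pmatrix}2(w+w^{-1})&4w^{-2}-1\\
1-4w^2&2(w+w^{-1})\end{pmatrix},\qquad
U(\tfrac12)=\begin{pmatrix}1&3\\0&1\end{pmatrix}.$$
Suppose $A_0=(3+3z,\ 1)^T$. The orthogonal projection onto $A_0$ has
the denominator $1+9(1+z)(1+z^{-1})$. On the other hand, with
$D=\diag(z,1)$, the column
$$\xi=UDUD^{-1}\begin{pmatrix}0\\1\end{pmatrix}$$
has entries in $R$ and satisfies $\xi^*\xi=1$ and $\xi(\frac12)=A_0$.
So $\pi=\xi\xi^*$ satisfies \eqref{res} for every $B_0$ with
$B_0A_0=0$.
\end{eg}

\section{Removal of denominators}

We first remove the poles in $w$.

\begin{prop}\label{wpoles}
Suppose $A$ is a matrix over $S$ and $A^*A$ is a matrix over $R$. Then
there is a product $g$ of simple elements such that $gA$ is a matrix
over $R$.
\end{prop}

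\begin{proof}
Use induction on $\sum_P\nu_P(A)$. If this sum is zero, take $g=\I$.
Otherwise choose $P$ with $\nu_P(A)\geq1$. By Theorem \ref{BT} (1) and
Corollary \ref{proj}, there is a Hermitian projection $\pi$ over $R$
that satisfies \eqref{res}. By Theorem \ref{BT} (2), $g_{P,\pi}A$
satisfies the hypothesis again and has a smaller sum.
\end{proof}

The passage from $K$ to $S$ is a problem in one variable over the field
$F$. The next two results are versions of Harder's theorem and of the
Cassels--Pfister theorem (cf.\ \cite{Knus,Lam}). We include proofs for
our involution.

We use the Birkhoff factorization, which holds over any field
\cite{HM}: each $G\in GL_N(F[z^{\pm1}])$ can be written as
\begin{equation}\label{birk}
G=G_-\,\diag(z^{k_1},\ldots,z^{k_N})\,G_+
\end{equation}
with $G_-\in GL_N(F[z^{-1}])$, $G_+\in GL_N(F[z])$ and $k_j\in\Z$.

\begin{lem}\label{harder}
If $G\in GL_N(S)$ is non-negative, then $G=C^*C$ for some
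$C\in GL_N(S)$.
\end{lem}

\begin{proof}
Replace $G$ by $(G_+^{-1})^*\,G\,G_+^{-1}$. Since $(G_+^{-1})^*$ lies in
$GL_N(F[z^{-1}])$, we may assume that $G_+=\I$ in \eqref{birk}.

Because $G$ is non-negative and invertible, its diagonal entries
$G_{jj}$ are non-zero. They are fixed by $*$, so each contains a power
$z^i$ with $i\geq0$. But $G_{jj}\in z^{k_j}F[z^{-1}]$. Hence $k_j\geq0$
for all $j$. The determinant of $G$ is $c\,z^{\sum k_j}$ with $c\in F$,
and it is fixed by $*$. So $\sum k_j=0$, and all $k_j$ vanish. Thus $G$
is a matrix over $F[z^{-1}]$, and $G=G^*$ forces it to be a matrix over
$F$.

Diagonalize this Hermitian matrix over $F$. Each diagonal entry is a
non-zero rational function $u/v$, with $u,v\in\kk[w]$, that is
non-negative on the circle. By the Fej\'er--Riesz theorem,
$uv^*=\ell^*\ell$. So $u/v=(\ell/v)^*(\ell/v)$, and the Lemma follows.
\end{proof}

\begin{prop}\label{zpoles}
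Suppose $B$ is an $N\times n$ matrix over $K$ and $B^*B$ is a matrix
over $S$. Then there is a unitary matrix $g$ over $K$ such that $gB$ is
a matrix over $S$.
\end{prop}

\begin{proof}
A {\it lattice} is a finitely generated $S$-submodule of $K^N$ that
spans $K^N$. Since $S$ is a principal ideal domain, each lattice has
the form $\La=ES^N$ with $E\in GL_N(K)$. Its dual is
$$\La^\#=\{x\in K^N\mid x^*y\in S\ \text{ for all }y\in\La\}
=(E^*)^{-1}S^N.$$
So $\La^{\#\#}=\La$. Clearly $(\La+\La')^\#=\La^\#\cap\La'^\#$, and
taking duals gives $(\La\cap\La')^\#=\La^\#+\La'^\#$.

Let $\La_0=S^N$, which is its own dual. Choose a non-zero $q\in S$ such
that $q^*B$ is a matrix over $S$, and let $\La=BS^n+q\La_0$. This is a
lattice, and the hypothesis on $B^*B$ gives $\La\subset\La^\#$. Set
$$\La_1=\La+(\La^\#\cap\La_0).$$
Because $\La\subset\La^\#$, the modular law shows that
$$\La_1^\#=\La^\#\cap(\La+\La_0)=\La+(\La^\#\cap\La_0)=\La_1 .$$
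Write $\La_1=ES^N$. Then $\La_1^\#=\La_1$ means $E^*E\in GL_N(S)$. By
Lemma \ref{harder}, $E^*E=C^*C$ with $C\in GL_N(S)$. So $g=CE^{-1}$ is
unitary and $g\La_1=S^N$. The columns of $B$ lie in $\La_1$, hence $gB$
is a matrix over $S$.
\end{proof}

Applying Proposition \ref{zpoles} and then Proposition \ref{wpoles}, we
obtain

\begin{thm}\label{main}
Let $B$ be an $N\times n$ matrix over $K$ such that $H=B^*B$ is a
matrix over $R$. Then there is a unitary matrix $g$ over $K$ such that
$A=gB$ is a matrix over $R$. In particular, $A^*A=H$.
\end{thm}

\section{The least number of squares}

By Theorem \ref{main}, it remains to solve \eqref{FR} over the field
$K$. For this we need two standard facts.

\begin{enumerate}
\item[(a)] A $3$-fold Pfister form
$\langle1,a_1\rangle\otimes\langle1,a_2\rangle\otimes\langle1,a_3\rangle$
over $E=\R(x,y)$ that is indefinite for every ordering of $E$ is
hyperbolic. Indeed, it is torsion in the Witt ring by Pfister's
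local-global principle, and $I^3E$ is torsion free because $E$ has
transcendence degree $2$ over $\R$ (see \cite[Chapters VIII, XI]{Lam}
and \cite[section 35]{EKM}).
\item[(b)] (Artin--Lang) If finitely many elements of $\R(x,y)$ are
positive for some ordering, then they are all positive on a non-empty
open subset of $\R^2$ (see \cite{BCR}).
\end{enumerate}

\begin{lem}\label{pfister}
If $f_1,f_2\in K$ are non-negative and non-zero, then there exist
$a_1,a_2\in K$ with $f_1a_1^*a_1+f_2a_2^*a_2=1$.
\end{lem}

\begin{proof}
Define $\epsilon,x,y\in K$ by
\begin{align*}
\epsilon&=i,& x&=i\,\frac{1-z}{1+z},& y&=i\,\frac{1-w}{1+w}
&&\text{if }\kk=\C,\\
\epsilon&=w-w^{-1},& x&=\epsilon\,\frac{1-z}{1+z},& y&=w+w^{-1}
&&\text{if }\kk=\R.
\end{align*}
In both cases $x$ and $y$ are fixed by $*$, $\epsilon^*=-\epsilon$, and
$K=E(\epsilon)$ with $E=\R(x,y)$. So $E$ is the fixed field of $*$. The
element $d=\epsilon^2$ is $-1$ or $y^2-4$, and the quadratic form
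$a\mapsto a^*a$ on the $E$-vector space $K$ is $\langle1,-d\rangle$.

Each real point $(x,y)$ with $d<0$ comes from a point of $T^2$. This is
clear for $\kk=\C$. For $\kk=\R$, the inequality $|y|<2$ gives $|w|=1$
and makes $\epsilon$ purely imaginary. Then $(1-z)/(1+z)$ is purely
imaginary, so $|z|=1$.

Hence by (b) there is no ordering of $E$ for which $d$ and $f_1$ are
both negative. By (a), the form
$$\langle1,-d\rangle\otimes\langle1,-f_1\rangle\otimes
\langle1,-f_2\rangle$$
is hyperbolic. It has a totally isotropic subspace of dimension $4$, so
its $6$-dimensional subform
$\langle1,-d\rangle\otimes\langle1,-f_1,-f_2\rangle$ is isotropic. Thus
there are $a_0,a_1,a_2\in K$, not all zero, with
$$a_0^*a_0=f_1a_1^*a_1+f_2a_2^*a_2 .$$
Both terms on the right are non-negative on $T^2$, so $a_0\neq0$.
Divide $a_1$ and $a_2$ by $a_0$.
\end{proof}

Let $H$ be a non-negative matrix over $R$, of rank $r\geq1$ over $K$.
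The matrix $\wedge^rH$ of its $r\times r$ minors is non-negative and
has rank one. Since $R$ is a unique factorization domain, the column
space of $\wedge^rH$ is spanned by a column $\xi=(\xi_J)$ over $R$
whose entries have no common factor. Then
\begin{equation}\label{Delta}
\wedge^rH=\Delta(H)\,\xi\xi^*
\end{equation}
for some non-negative $\Delta(H)\in K$. The entries of $\xi\xi^*$ have
no common factor either. So $\Delta(H)$ lies in $R$ and is a greatest
common divisor of the $r\times r$ minors of $H$. The units of $R$ are
the monomials $cz^jw^l$, so $\Delta(H)$ is well defined up to a
positive constant. If $H$ has full rank, then $\Delta(H)=\det H$.

\begin{thm}\label{rows}
Let $H$ be a non-negative $n\times n$ matrix over $R$ of rank $r\geq1$.
\begin{enumerate}
\item There is an $(r+1)\times n$ matrix $A$ over $R$ with $A^*A=H$.
\item There is an $r\times n$ matrix $A$ over $R$ with $A^*A=H$ if and
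only if $\Delta(H)=p^*p$ for some $p\in R$.
\end{enumerate}
\end{thm}

\begin{proof}
Diagonalize $H$ over $K$. This gives
$H=C^*\diag(f_1,\ldots,f_r)\,C$, where $C$ is an $r\times n$ matrix
over $K$ and the $f_j$ are non-negative and non-zero. By Lemma
\ref{pfister}, the Hermitian form $\diag(f_1,f_2)$ has a vector of
length one. Splitting it off shows that this form is equivalent to
$\diag(1,f')$ with $f'$ non-negative. Repeating the step and changing
$C$, we reach
\begin{equation}\label{diag}
H=C^*\diag(1,\ldots,1,f)\,C,
\end{equation}
with $f$ non-negative and non-zero.

(1) Lemma \ref{pfister} with $f_1=f_2=1/f$ gives
$f=a_1^*a_1+a_2^*a_2$. Replace the last row of $C$ by its multiples by
$a_1$ and by $a_2$. The result is a matrix $B$ over $K$ with $r+1$ rows
and $B^*B=H$. Now apply Theorem \ref{main}.

(2) Choose a set $J$ of $r$ indices with $\xi_J\neq0$, and let $C_J$ be
the matrix formed by the corresponding columns of $C$. Compute the
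principal minor $\det H_{JJ}$ from \eqref{Delta} and from \eqref{diag}:
$$\Delta(H)\,\xi_J^*\xi_J=\det H_{JJ}=f\,(\det C_J)^*\det C_J .$$
If $\Delta(H)=p^*p$, it follows that $f=a^*a$ for some $a\in K$.
Multiplying the last row of $C$ by $a$ gives a factor of $H$ over $K$
with $r$ rows, and Theorem \ref{main} gives one over $R$.

Conversely, suppose $H=A^*A$ and $A$ has $r$ rows. Then
$\det H_{JJ}=(\det A_J)^*\det A_J$. So $\Delta(H)=c^*c$ with
$c=\det A_J/\xi_J\in K$. By Theorem \ref{main} with $N=n=1$, we may
replace $c$ by an element of $R$.
\end{proof}

A factor with fewer than $r$ rows cannot exist. So Theorem \ref{rows}
determines the least $N$ in \eqref{FR} for every $H$.

\begin{cor}\label{two}
If $f\in\kk[z^{\pm1},w^{\pm1}]$ is non-negative on $T^2$, then there
are $p,q\in\kk[z,w]$ such that $f=|p|^2+|q|^2$ on $T^2$.
\end{cor}

\begin{proof}
Apply Theorem \ref{rows} (1) with $n=1$, and multiply $A$ by a monomial
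to clear negative powers.
\end{proof}

\begin{eg}
The bound $r+1$ is attained.

The non-negative polynomial $f=4-z-z^{-1}-w-w^{-1}$ is irreducible in
$R$, so it is not of the form $p^*p$. Hence $\diag(1,\ldots,1,f)$ of
size $r$ needs $r+1$ rows.
\end{eg}

The {\it Pythagoras number} of a commutative ring is the least $N$ such
that every sum of squares in the ring is a sum of $N$ squares.

\begin{cor}
The coordinate ring
$$\R[T^2]=\R[x_1,y_1,x_2,y_2]/(x_1^2+y_1^2-1,\ x_2^2+y_2^2-1)$$
of the real torus has Pythagoras number $4$.
\end{cor}

\begin{proof}
This ring consists of the elements of $\C[z^{\pm1},w^{\pm1}]$ that are
fixed by $*$. Taking real and imaginary parts in Corollary \ref{two}
shows that four squares suffice. The field of fractions of $\R[T^2]$ is
$\R(x,y)$. Cassels, Ellison and Pfister \cite{CEP} proved that this
field contains a sum of squares that is not a sum of three squares.
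Multiply it by a square to clear the denominators.
\end{proof}

\section{Matrix extension and wavelets}

\begin{thm}\label{ext}
\
\begin{enumerate}
\item Let $Q$ be an $N\times N$ Hermitian projection over $R$ of rank
$r$. Then there is a unitary matrix $U$ over $R$ with
$Q=U\,\diag(\I_r,0)\,U^*$.
\item Let $V$ be an $N\times n$ matrix over $R$ with $V^*V=\I$. Then
there is an $N\times(N-n)$ matrix $W$ over $R$ such that $(V,W)$ is
unitary.
\item If $H\in GL_n(R)$ is non-negative, then $H=A^*A$ for some
$A\in GL_n(R)$.
\end{enumerate}
\end{thm}

\begin{proof}
Note that a non-negative unit of $R$ is a positive constant. So (3)
follows from Theorem \ref{rows} (2).

We claim that a Hermitian projection $Q$ over $R$ of rank $r\geq1$ can
be written as $Q=WW^*$, where $W$ is a matrix over $R$ with $r$
columns. The matrix $\wedge^rQ$ is a projection of rank one, so its
trace is $1$. By \eqref{Delta}, $\Delta(Q)\,\xi^*\xi=1$. Thus
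$\Delta(Q)$ is a positive constant, and the claim follows from Theorem
\ref{rows} (2).

For (1), apply the claim to $Q$ and to $\I-Q$, and get $W_1$ and $W_2$.
The square matrix $U=(W_1,W_2)$ satisfies $UU^*=\I$ and
$U\diag(\I_r,0)U^*=Q$. For (2), apply the claim to $\I-VV^*$, which has
rank $N-n$. Then $(V,W)$ is square and $VV^*+WW^*=\I$.
\end{proof}

Let $M$ be an integer $2\times2$ matrix whose eigenvalues have modulus
greater than $1$, and let $m=|\det M|$. Given $\phi\in L^2(\R^2)$, let
$V_j$ be the closed span of the functions $\phi(M^jx-\alpha)$,
$\alpha\in\Z^2$. Then $\phi$ is an {\it orthonormal scaling function}
if its integer translates are orthonormal and the spaces $V_j$ increase
with $j$, with dense union and zero intersection.

\begin{cor}\label{wavelet}
Let $\phi$ be a compactly supported orthonormal scaling function on
$\R^2$. Then there are $\psi_1,\ldots,\psi_{m-1}$, each a finite linear
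combination of the functions $\phi(Mx-\alpha)$, such that
$$\{m^{j/2}\psi_l(M^jx-\alpha)\mid j\in\Z,\ \alpha\in\Z^2,\
1\leq l\leq m-1\}$$
is an orthonormal basis of $L^2(\R^2)$. In particular, the $\psi_l$
have compact support and are at least as smooth as $\phi$. They can be
chosen real if $\phi$ is real.
\end{cor}

\begin{proof}
Let $\gamma_1,\ldots,\gamma_m$ represent $\Z^2/M\Z^2$, and let
$e_1,\ldots,e_m$ be the standard basis of $\C^m$. The assignment
$$m^{1/2}\phi(M(x-\beta)-\gamma_l)\ \longmapsto\
z^{\beta_1}w^{\beta_2}e_l,\qquad\beta\in\Z^2,$$
identifies $V_1$ isometrically with $L^2(T^2,\C^m)$. Integer
translations become multiplications by monomials.

Let $v$ be the image of $\phi$. Since $\phi$ has compact support, it is
orthogonal to all but finitely many $\phi(Mx-\alpha)$. So $v\in R^m$,
where we take $\kk=\R$ if $\phi$ is real. The translates of $\phi$ are
orthonormal, so $v^*v=1$. Extend $v$ to a unitary matrix over $R$ by
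Theorem \ref{ext} (2), and let $\psi_1,\ldots,\psi_{m-1}\in V_1$
correspond to the new columns.

Multiplication by this matrix is a unitary operator on $L^2(T^2,\C^m)$.
So the translates of $\phi,\psi_1,\ldots,\psi_{m-1}$ form an
orthonormal basis of $V_1$, and those of the $\psi_l$ form one of
$V_1\ominus V_0$. Finally, $L^2(\R^2)$ is the orthogonal sum of the
dilates $V_{j+1}\ominus V_j$ of this space.
\end{proof}

For a refinable function whose translates need not be orthonormal, the
unitary extension principle of Ron and Shen \cite{RS} produces a tight
wavelet frame with $L$ generators from columns $b_1,\ldots,b_L\in R^m$
such that
\begin{equation}\label{UEP}
vv^*+b_1b_1^*+\cdots+b_Lb_L^*=\I .
\end{equation}
Here $v\in R^m$ is the column of refinement coefficients, arranged as
above. A necessary condition is $v^*v\leq1$ on $T^2$. Lai and
St\"ockler \cite{LS} reduced \eqref{UEP} to writing $1-v^*v$ as a sum
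of squares. Charina, Putinar, Scheiderer and St\"ockler \cite{CPSS}
deduced that in two variables the condition is sufficient for some $L$.
Theorem \ref{rows} (1), applied to $\I-vv^*$, gives a bound that does
not depend on $v$:

\begin{cor}
If $v\in R^m$ and $v^*v\leq1$ on $T^2$, then \eqref{UEP} has a solution
with $L=m+1$.
\end{cor}

Our last application is to flat bands in lattice models. An operator on
$\ell^2(\Z^2,\C^N)$ that commutes with translations is {\it strictly
local} if it preserves the finitely supported vectors. Sathe, Harper
and Roy \cite{SHR} studied when the image of a strictly local
projection has an orthonormal basis of compactly supported Wannier
functions. They obtained such bases in one dimension, and partial
results in higher dimensions.

\begin{cor}
The image of a translation invariant, strictly local orthogonal
projection on $\ell^2(\Z^2,\C^N)$ has an orthonormal basis that
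consists of the translates of finitely many finitely supported vectors.
\end{cor}

\begin{proof}
The Fourier transform turns the operator into a Hermitian projection
$Q$ over $R$. Take the first $r$ columns of the matrix $U$ in Theorem
\ref{ext} (1).
\end{proof}

\section{Remarks on degrees and on more variables}

\begin{rem}
Our construction does not bound the degree of $A$ in terms of the
degree of $H$. In Theorem \ref{interp}, a large $c\in\kappa$ is reached
as a sum of many small ones, and each of them raises the degree in $w$.
This is unavoidable in Theorem \ref{rows}: Scheiderer proved in
\cite{Sch05} that sums of squares on a compact real surface admit no
degree bounds, even when any number of squares is allowed.
\end{rem}

\begin{eg}
Theorems \ref{main} and \ref{rows} fail in three variables.

Motzkin's form $\mu=x^4y^2+x^2y^4+t^6-3x^2y^2t^2$ is non-negative but
is not a sum of squares of real forms. Let
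$$f=\mu(\sin\theta_1,\sin\theta_2,\sin\theta_3).$$
By Artin's theorem, $f=B^*B$ for a column $B$ of rational functions on
$T^3$. If $f=A^*A$ for a column of trigonometric polynomials, then the
lowest order Taylor terms at $\theta=0$ would write $\mu$ as a sum of
squares. So no such $A$ exists, of any length.
\end{eg}

This example says nothing about Theorem \ref{ext}, and we do not know
whether matrix extension is always possible in three or more variables.
Our proof uses two variables in two places. After Proposition
\ref{zpoles} the remaining denominators depend on $w$ alone, and the
residues in Corollary \ref{proj} are matrices over a Euclidean ring.

\end{document}
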